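\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,paralist,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\red}{\mathrm{red}}
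\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title{Reductions modulo $p$ of domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Which complete local domains over an algebraically closed field of characteristic $p$ have the form $(R/pR)_{\red}$, with $R$ a complete local domain of characteristic $0$? Hypersurfaces do, and so do domains of dimension at most $2$. We show that there are counterexamples in every other dimension and codimension, for every $p$. In particular, we find a surface in $\PP^4$ no multiple of which lifts to characteristic $0$, and a prime ideal of a ramified regular local ring that supports no liftable module. The latter answers negatively the version up to support of the lifting problem of Grothendieck and Hochster.
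\end{abstract}

\section{Introduction}

Which rings can be obtained from a complete local domain $R$ by killing one element $x$, and then the nilpotents? By a theorem of Grothendieck they are connected in codimension $1$. Prompted by a problem of Lyubeznik, Varbaro \cite{Va} gave evidence that no further restriction should be expected. His rings contain a field, and in that setting a domain $A$ causes no difficulty, since $A=A[[x]]/(x)$.

This note shows that the answer changes when $R$ has mixed characteristic and $x=p$. Our main result is the following (Theorems \ref{t:main} and \ref{t:sharp}).

\begin{quote}\em
Let $\kk$ be an algebraically closed field of characteristic $p>0$. There is a $3$-dimensional complete normal domain $A$ over $\kk$, with an isolated singularity, such that no finite extension of $A$ has the form $(R/pR)_{\red}$ with $R$ a Noetherian local ring without $p$-torsion. Dropping the conditions on the singularities, there are such domains of dimension $d$ and codimension $c$ in a power series ring exactly when $d\geq 3$ and $c\geq 2$.
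\end{quote}

As a consequence, Grothendieck's lifting problem for modules over regular local rings has a negative answer even if only the support of the module is prescribed (Corollary \ref{c:hoc}). On the way we construct a smooth projective surface that is not dominated by the reduced special fibre of any proper flat scheme over a mixed characteristic discrete valuation ring (Theorem \ref{t:proj}). For smooth special fibres this is the main theorem of van Dobben de Bruyn \cite{vDdB}.

\section{Liftings up to radical of a complete local domain}

Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$, $W$ is its ring of Witt vectors, and local rings are Noetherian. Let $A$ be a complete local domain with coefficient field $\kk$. We say that $A$ \emph{lifts up to radical} if $A\cong (R/pR)_{\red}$ for some complete local domain $R$ of characteristic $0$.

\begin{lemma}\label{l:equiv}
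Let $A=\kk[[z_1,\ldots,z_n]]/\pp$ be a domain of dimension $d$. The following are equivalent:
\begin{compactitem}
\item[{\rm (i)}] there is a prime $P\subseteq W[[z_1,\ldots,z_n]]$ with $p\notin P$ and $V(P,p)=V(\pp)$;
\item[{\rm (ii)}] $A$ lifts up to radical;
\item[{\rm (iii)}] there are a complete local ring $R$, of dimension $d+1$ and residue characteristic $p$, and a finite ring homomorphism $A\to (R/pR)_{\red}$.
\end{compactitem}
\end{lemma}
\begin{proof}
Only (iii)$\Rightarrow$(i) needs an argument. Dividing by a minimal prime, we may assume that $R$ is a domain. Then $p\neq 0$ in $R$, as $\dim R/pR\leq d$. The given map identifies the residue field of $R$ with $\kk$. This makes $R$ a $W$-algebra, and the map is $\kk$-linear because a perfect coefficient field is unique. Lifting the images of the $z_i$ gives a finite map $W[[z]]\to R$; let $P$ be its kernel. By lying over, $V(P,p)$ is the image of $\Spec R/pR$, so it is contained in $V(\pp)$. Having dimension $d$, it equals $V(\pp)$.
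\end{proof}

\begin{remark}\label{r:finite}
By (iii), if some finite extension of $A$ is $(R/pR)_{\red}$ for a local ring $R$ without $p$-torsion, then $A$ lifts up to radical. Condition (i) means that a positive multiple of the cycle $[V(\pp)]$ is the reduction of an effective cycle.
\end{remark}

The classical restriction on hypersurface sections is the following.

\begin{theorem}[Grothendieck, Expos\'e XIII, Th\'eor\`eme 2.1 in \cite{SGA2}]\label{t:conn}
Let $(R,\mm)$ be a complete local domain of dimension $e\geq 3$, and $x\in\mm$. Then $\Spec R/xR$ remains connected after removing a closed subset of dimension at most $e-3$.
\end{theorem}

It says nothing when $(R/xR)_{\red}$ is a domain. There are many rings and varieties with no flat lifting to characteristic $0$, but to exclude a lifting up to radical one must exclude liftings of all nilpotent thickenings of all finite covers, however singular. The closest result we know is global and concerns smooth covers.

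\begin{theorem}[van Dobben de Bruyn, 2021, Theorem 1 in \cite{vDdB}]\label{t:vddb}
There is a smooth projective surface over $\overline{\FF}_p$ that is not rationally dominated by any smooth proper variety which lifts to characteristic $0$.
\end{theorem}

More recently, Hu and Zhang \cite{HZ} found a variety that does not lift because its $\ell$-adic cohomology ring has no $\Q$-form. We will also use cohomology, but we need an obstruction that passes to larger cohomology rings. These results leave open:

\begin{question}\label{q:main}
Does every complete local domain with coefficient field $\kk$ lift up to radical?
\end{question}

A second motivation comes from intersection multiplicities. Write a complete ramified regular local ring as $S=Q/(x)$, with $Q$ regular and unramified. Grothendieck asked whether every finitely generated $S$-module is $N/xN$ for a finitely generated $Q$-module $N$ on which $x$ is regular. This would imply Serre's conjectures on multiplicities. Hochster \cite{Ho} gave a counterexample, and pointed out that much less would suffice: it is enough to lift, for each prime $\mathfrak P\subseteq S$, one module with support $V(\mathfrak P)$. We refer to \cite{Da} for the history, and to \cite{KS,ST} for the related notion of Serre lift. A proof of Serre's positivity conjecture has recently been announced in \cite{OA}. Corollary \ref{c:hoc} will show that the liftings required by the older strategy need not exist.

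We begin with the cases in which Question \ref{q:main} has a positive answer. The idea of lifting a surface singularity through its resolution is due to Artin \cite{Ar1}; we include a proof of the statement we need.

\begin{theorem}\label{t:pos}
A domain $A=\kk[[z_1,\ldots,z_n]]/\pp$ lifts up to radical if $\pp$ has height at most $1$, or if $\dim A\leq 2$.
\end{theorem}
\begin{proof}
In the first case we lift a generator of $\pp$. In the second we may assume that $A$ is normal, by Remark \ref{r:finite}, and then that $\dim A=2$. By \cite[Theorem 3.8]{Ar2}, $A$ is the completion at a point $v$ of a normal affine surface $\Spec B$, smooth away from $v$. Let $Y\to\Spec B$ be a resolution. Then $H^1(Y,\O_Y)$ has finite dimension, and $H^2$ vanishes on coherent sheaves. So $Y$ has compatible smooth liftings $Y_r$ over $W/p^r$.

Fix a finite affine cover of $Y$, and let $K^\bullet$ be the inverse limit of the \v Cech complexes of the $\O_{Y_r}$. Its terms are $p$-adically complete and have no $p$-torsion. As $H^1(K^\bullet)/p\subseteq H^1(Y,\O_Y)$, successive approximation shows that $H^1(K^\bullet)$ is a finite $W$-module. Let $q=p^N$ kill its torsion.

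For $b\in B$, the $q$-th powers of local liftings of $b$ glue to a function $b'$ on $Y_{N+1}$. If $\delta_r:H^0(K^\bullet/p^r)\to H^1(K^\bullet)$ is the connecting map, then $\delta_1(b^q)=q\,\delta_{N+1}(b')=0$. Hence the ring $T=H^0(K^\bullet)$, which is $p$-adically complete and has no $p$-torsion, satisfies
\[B^q\subseteq T/pT\subseteq B.\]
Thus $T/pT$ is finite over $B^q\cong B$, and $T$ is Noetherian. Its completion at the maximal ideal under $v$ satisfies Lemma \ref{l:equiv}(iii).
\end{proof}

\section{A surface that no special fibre dominates}

Fix a prime $\ell\neq p$ and an isomorphism $\Z_\ell(1)\cong\Z_\ell$ over $W$. For a scheme $Z$ put
\[H^i(Z)=\Big(\varprojlim_r H^i_{\text{\'et}}(Z,\Z/\ell^r)\Big)\otimes\Q_\ell .\]
We will use two standard facts.

\begin{compactitem}
\item[(F1)] Let $Z,Z'$ be connected Noetherian schemes, and let $\pi_1^\ell(Z)$ be the maximal pro-$\ell$ quotient of $\pi_1(Z)$. A continuous homomorphism $\pi_1(Z')\to\pi_1^\ell(Z)$ induces a map $H^1(Z)\to H^1(Z')$ that preserves all relations $\sum v_iv_i'=0$ among cup products. Indeed, by the Hochschild--Serre sequence, $H^i(\pi_1^\ell(Z),\Z/\ell^r)\to H^i(Z,\Z/\ell^r)$ is bijective for $i=1$ and injective for $i=2$.
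\item[(F2)] If $Z$ is projective over an algebraically closed field, a class $\xi\in H^{2n}(Z)$ has an integral $\int_\zeta\xi$ over each $n$-cycle $\zeta$. Integrals are compatible with rational equivalence, push-forward and first Chern classes. If $Z$ is flat and projective of relative dimension $n$ over a discrete valuation ring containing $W$, then $\xi\in H^{2n}(Z)$ has the same integral over the two geometric fibres \cite[XVIII, 2.9]{SGA4}.
\end{compactitem}

\medskip

The strategy of opposing maps to curves of genus at least $2$ to supersingular endomorphisms comes from \cite{vDdB}. We encode the endomorphisms by the configuration of maps used in the theory of algebraic matroids, as in \cite{EH}.

\begin{example}\label{ex:X}
Let $E$ be a supersingular elliptic curve over $\kk$. By Deuring's theorem, $\End(E)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. So the action on the tangent space, $d:\End(E)\to\kk$, has image $\FF_{p^2}$. Put $\phi_3=1$, and choose $\phi_4,\phi_5\in\End(E)$ such that
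\[d\phi_4,d\phi_5\notin\FF_p,\qquad d\phi_4\neq d\phi_5,\qquad \phi_4\phi_5\neq\phi_5\phi_4 .\]
The last condition can be arranged by adding to $\phi_5$ an element of $p\End(E)$, since $\phi_4$ is not central. Define $q_1,\ldots,q_5:E^2\to E$ by
\[q_1(x,y)=x,\qquad q_2(x,y)=y,\qquad q_j(x,y)=x+\phi_j(y)\quad (j=3,4,5).\]
For $i\neq j$, the map $(q_i,q_j):E^2\to E^2$ is an \'etale isogeny.

Let $\gamma:C\to E$ be a finite separable map from a smooth projective curve of genus at least $2$. Let $\gamma_1,\ldots,\gamma_5$ be the composites of $\gamma$ with general translations. Then for each $b\in E^2$ there are at most two indices $i$ such that $q_i(b)$ is a branch point of $\gamma_i$. Let $X$ be a connected component of the fibre product
\[\{(b,c_1,\ldots,c_5)\in E^2\times C^5 \ :\ q_i(b)=\gamma_i(c_i)\ \ \forall\ i\},\]
with projections $h:X\to E^2$ and $g_i:X\to C$. At each point of $X$, some $(g_i,g_j):X\to C^2$ is \'etale. So $X$ is a smooth projective surface, and $h$ is finite and surjective. Translations act trivially on $H^1(E)$, so $g_i^*\gamma^*=h^*q_i^*$, and
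\begin{equation}\label{e:rel}
g_j^*\gamma^*w=g_1^*\gamma^*w+g_2^*\gamma^*\phi_j^*w\qquad \forall\ w\in H^1(E),\ j=3,4,5.
\end{equation}
Finally, fix an ample line bundle $L_0$ on $E^2$ such that $L=h^*L_0$ gives a projectively normal embedding $X\subseteq\PP^{n-1}$, with $n\geq 6$.
\end{example}

Let $Y$ be a smooth complex projective surface. A \emph{fibration} is a surjection $\psi:Y\to\Gamma$ with connected fibres onto a smooth curve, taken up to isomorphism. We write $V_\psi=\psi^*H^1(\Gamma,\CC)$. Two distinct fibrations give a surjection $Y\to\Gamma\times\Gamma'$, which is injective on cohomology. Hence
\begin{equation}\label{e:two}
V_\psi\cap V_{\psi'}=0,\qquad V_\psi\otimes V_{\psi'}\hookrightarrow H^2(Y,\CC),\qquad \CC(\Gamma)\cap\CC(\Gamma')=\CC .
\end{equation}
By the Castelnuovo--de Franchis theorem, two independent holomorphic $1$-forms with zero wedge product lie in some $V_\psi$. We need the following form of Catanese's isotropic subspace theorem \cite{Ca}. We prove it because our subspace need not be stable under conjugation.

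\begin{lemma}\label{l:iso}
Let $V\subseteq H^1(Y,\CC)$ be a subspace of dimension at least $4$ such that $\bigwedge^2V\to H^2(Y,\CC)$ has rank at most $1$. Then $V\subseteq V_\psi$ for some fibration $\psi$.
\end{lemma}
\begin{proof}
We first show that independent classes $v,v'$ with $vv'=0$ lie in some $V_\psi$. Write $v=a+\bar b$ and $v'=a'+\bar b'$, with $a,b,a',b'$ holomorphic. Then $a\wedge a'=b\wedge b'=0$, and $a\bar b'=a'\bar b$ in cohomology. If both pairs $a,a'$ and $b,b'$ are independent, each lies in some $V_\psi$, and the two fibrations agree by \eqref{e:two}.

Otherwise, up to conjugation and a change of basis of $\langle v,v'\rangle$, we have $b'=0$. Then $a'\neq0$ and $a'\bar b=0$. So $\int a'\wedge b\wedge\overline{a'\wedge b}=0$, that is, $a'\wedge b=0$. The forms $a,b$ are not both multiples of $a'$: since $a'\bar a'\neq 0$ in cohomology, this would give $b=0$, making $v,v'$ dependent. So $a'$ lies in some $V_\psi$, unique by \eqref{e:two}. By Castelnuovo--de Franchis, $a$ and $b$ lie in it too.

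Now take any nonzero $v,v'\in V$. The classes in $V$ killed by both form a space of dimension at least $2$, so one of them, $v''$, is a multiple of neither. By the above and \eqref{e:two}, the classes $v,v'',v'$ lie in the same $V_\psi$, which is determined by $v$.
\end{proof}

\begin{proposition}\label{p:hodge}
Let $X$ be as in Example \ref{ex:X}, and let $Y$ be a smooth connected projective surface over an algebraically closed field of characteristic $0$. There is no linear map $\alpha:H^1(X)\to H^1(Y)$ such that:
\begin{compactitem}
\item[{\rm (a)}] for each $i$, the map $\bigwedge^2H^1(C)\to H^2(Y)$ induced by $\alpha g_i^*$ factors through $H^2(C)$;
\item[{\rm (b)}] the map $\bigwedge^4H^1(E^2)\to H^4(Y)$ induced by $\alpha h^*$ is nonzero.
\end{compactitem}
\end{proposition}
\begin{proof}
Suppose that $\alpha$ exists. Since $Y$ is defined over a countable field, we may assume that it is a complex surface. We extend all coefficients along an embedding $\Q_\ell\subseteq\CC$.

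Put $\alpha_i=\alpha g_i^*$. By (a), $\alpha_i(v)\alpha_i(v')=\langle v,v'\rangle e_i$ for some $e_i\in H^2(Y,\CC)$, where $\langle\ ,\ \rangle$ is the intersection form of $C$. For $i\neq j$ we have $H^1(E^2)=q_i^*H^1(E)\oplus q_j^*H^1(E)$, so (b) gives $e_ie_j\neq0$. In particular $e_i\neq 0$, and $\alpha_i$ is injective. By Lemma \ref{l:iso} its image lies in $V_i=V_{\psi_i}$ for a fibration $\psi_i:Y\to\Gamma_i$. The five fibrations are distinct, since $e_i\in\psi_i^*H^2(\Gamma_i,\CC)$ and $e_ie_j\neq 0$.

For $j=3,4,5$, consider
\[K_j=\{(v_1,v_2)\in V_1\oplus V_2\ :\ v_1+v_2\in V_j\}.\]
It is the direct sum of its holomorphic part $K_j^{1,0}$ and of the conjugate of $K_j^{1,0}$. We claim that $\dim K_j^{1,0}\leq1$; this is the classical bound on the rank of a $3$-web. Let $\omega_1+\omega_2=\omega_j$ be a nontrivial relation among holomorphic forms $\omega_i\in V_i$. By \eqref{e:two}, all three are nonzero and $\omega_1\wedge\omega_2\neq0$. Any other relation reads $r_1\omega_1+r_2\omega_2=r_j\omega_j$ with $r_i\in\CC(\Gamma_i)$. Then $r_1=r_j=r_2$, which is a constant by \eqref{e:two}. This proves the claim.

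The maps $\beta_i=\alpha_i\gamma^*$ are injective, and $H^1(E)$ has dimension $2$. So the claim and \eqref{e:rel} give
\[K_j=\{(\beta_1w,\ \beta_2\phi_j^*w)\ :\ w\in H^1(E)\},\qquad \dim K_j^{1,0}=1 .\]
For $i=1,2$ put $N_i=\beta_i^{-1}(H^{1,0}(Y))$ and $N_i'=\beta_i^{-1}(H^{0,1}(Y))$, so that $N_i\cap N_i'=0$. The automorphism $\phi_j^*$ takes a nonzero vector of $N_1$ into $N_2$, and a nonzero vector of $N_1'$ into $N_2'$. Hence these four spaces are lines, $\phi_j^*N_1=N_2$ and $\phi_j^*N_1'=N_2'$. For $j=3$ this says that $N_1=N_2$ and $N_1'=N_2'$. Therefore $\phi_4^*$ and $\phi_5^*$ are simultaneously diagonalizable. This is absurd, as $\End(E)$ acts faithfully on $H^1(E)$.
\end{proof}

\begin{theorem}\label{t:proj}
Let $O$ be a discrete valuation ring of characteristic $0$ with residue field $\kk$, and let $\cX$ be a proper flat $O$-scheme. There is no surjective $\kk$-morphism $(\cX_\kk)_{\red}\to X$.
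\end{theorem}
\begin{proof}
Suppose there is one. We may assume that $O$ is complete. Passing to a component and using Chow's lemma, we may also assume that $\cX$ is integral and projective, of relative dimension $m\geq2$. Proper base change gives a ring homomorphism $H^*(X)\to H^*(\cX_\kk)=H^*(\cX)$. Let $\Theta$ be the image of $c_1(L)$, and let $\eta$ be a very ample class on $\cX$.

The integral of $\Theta^2\eta^{m-2}$ is nonnegative on each component of $\cX_\kk$, and positive on one that dominates $X$. By (F2) it is nonzero on the geometric generic fibre. So this fibre contains an integral surface over which $\Theta^2$ has nonzero integral. Let $Y$ be a resolution of it. Since $c_1(L)^2$ comes from $H^4(E^2)=\bigwedge^4H^1(E^2)$, the ring homomorphism $H^*(X)\to H^*(Y)$ contradicts Proposition \ref{p:hodge}.
\end{proof}

Since $X\subseteq C^5$ embeds in an abelian variety, rational maps from smooth varieties to $X$ are morphisms. So Theorem \ref{t:proj} implies Theorem \ref{t:vddb}.

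\section{Question \ref{q:main} has a negative answer}

From now on $A$ is the completion, at the homogeneous maximal ideal, of the coordinate ring of the surface $X\subseteq\PP^{n-1}$ of Example \ref{ex:X}. It is a normal domain of dimension $3$ with an isolated singularity.

Theorem \ref{t:proj} only excludes graded liftings of $A$. An arbitrary lifting has an affine generic fibre, which a priori could be regular, and no projective variety in characteristic $0$ comes with it. We will produce one as an exceptional divisor over a point of the generic fibre. That topology can force a singularity to persist under deformation is a classical idea over $\CC$; see \cite{Ha}.

We use the following refinement of Grothendieck's local Lefschetz theorem \cite[Expos\'e X]{SGA2}, in which no depth condition is imposed along $V(x)$. Here $\Spec^o$ denotes the punctured spectrum.

\begin{theorem}[{\cite[Fundamental Groups of Schemes, section ``Finite \'etale covers of punctured spectra, II'']{Stacks}}]\label{t:lef}
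Let $(R,\mm)$ be a complete normal local domain of dimension at least $4$, let $0\neq x\in\mm$, and let $U=\Spec^o(R/xR)$. Restriction of finite \'etale covers is an equivalence
\[\varinjlim_\Omega\ \text{\rm F\'Et}(\Omega)\longrightarrow \text{\rm F\'Et}(U),\]
where $\Omega$ runs over the open neighbourhoods of $U$ in $\Spec^o(R)$. In other words, $U$ is connected and $\pi_1(U)=\varprojlim\pi_1(\Omega)$.
\end{theorem}

We also need two lemmas. The first replaces a lifting by one whose singularities can be resolved.

\begin{lemma}\label{l:res}
Suppose that $A$ lifts up to radical. Then there are a $4$-dimensional complete normal local domain $R\supseteq W$ with residue field $\kk$, a finite $\kk$-algebra map $A\to(R/pR)_{\red}$, and a projective birational morphism $\pi:\cY\to\Spec R$ with $\cY$ regular and integral.
\end{lemma}
\begin{proof}
Let $f_1,\ldots,f_m\in W[z_1,\ldots,z_n]$ lift homogeneous generators of the ideal of $X$. Choose coordinates so that $z_1,z_2,z_3$ is a system of parameters of $A$. Let $T=W[[z_1,z_2,z_3]]$, and let $T^h\subseteq T$ be the henselization of $W[z_1,z_2,z_3]$ at $(p,z_1,z_2,z_3)$. Lemma \ref{l:equiv}(i) provides the following data: a finite $T$-algebra $R_0$ with $\Spec R_0\to\Spec T$ surjective, and elements $y_4,\ldots,y_n\in R_0$ such that, for some $N$,
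\[f_j(z_1,z_2,z_3,y_4,\ldots,y_n)^N\in pR_0\qquad\forall\ j.\]
These data, including finiteness and surjectivity, descend to a finitely generated $T^h$-subalgebra $T'\subseteq T$ by \cite[8.8.2 and 8.10.5]{EGA}. Artin approximation \cite[Theorem 1.10]{Ar2} gives a $T^h$-algebra map $T'\to T^h$. So, by base change, such data exist over $T^h$. Dividing by a prime over $(0)$, we get a finite extension domain $R_1\supseteq T^h$ and a $\kk[z_1,z_2,z_3]$-algebra map
\begin{equation}\label{e:map}
\kk[z_1,\ldots,z_n]/(f_1,\ldots,f_m)\longrightarrow (R_1/pR_1)_{\red}.
\end{equation}

The ring $R_1$ is the henselization, at a closed point, of an integral flat affine $W$-scheme $Z$ of finite type. By \cite[Theorem 6.5]{dJ} there is a projective, surjective, generically finite map $Z'\to Z$ with $Z'$ regular and integral. By excellence, $Z'\times_Z\Spec\widehat{R_1}$ is regular. Let $\cY$ be a connected component of it that dominates a $4$-dimensional component of $\Spec\widehat{R_1}$, and put $R=H^0(\cY,\O_\cY)$. Then $R$ is a normal domain, finite over $T$ and of dimension $4$, and $\cY\to\Spec R$ is projective and birational. Finally, \eqref{e:map} induces a finite map $A\to(R/pR)_{\red}$.
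\end{proof}

\begin{lemma}\label{l:gysin}
Let $S\supseteq W$ be an excellent normal domain of finite dimension, and let $\cZ\to\Spec S$ be projective and birational, with $\cZ$ regular and integral. Let $D_1,\ldots,D_s$ be exceptional prime divisors, and $\cZ^\circ=\cZ\setminus\bigcup D_j$. Then:
\begin{compactitem}
\item[{\rm (i)}] every continuous homomorphism $\pi_1(\cZ^\circ)\to\Z_\ell$ factors through $\pi_1(\cZ)$;
\item[{\rm (ii)}] the kernel of $H^2(\cZ)\to H^2(\cZ^\circ)$ is spanned by the classes $[D_j]$.
\end{compactitem}
\end{lemma}
\begin{proof}
For $\Lambda=\Z/\ell^r$, absolute purity \cite[Expos\'e XVI]{ILO} gives the exact sequence
\[0\to H^1(\cZ,\Lambda)\to H^1(\cZ^\circ,\Lambda)\to\bigoplus_j\Lambda D_j\to H^2(\cZ,\Lambda)\to H^2(\cZ^\circ,\Lambda).\]
The middle term is finite, so (ii) follows on passing to the limit.

A homomorphism as in (i) has residues $c_j\in\Z_\ell$ with $\sum c_j[D_j]=0$. Hence $\sum c_j(D_j\cdot\Gamma)=0$ for every curve $\Gamma$ in a fibre of $\cZ\to\Spec S$. By the negativity lemma (see \cite[\S2]{BMP} for excellent schemes), an exceptional $\Q$-divisor of degree $0$ on all such curves is zero. So this system of linear equations, which has integer coefficients, has no nonzero solution over $\Q$, and hence none over $\Q_\ell$. Thus all $c_j$ vanish.
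\end{proof}

\begin{theorem}\label{t:main}
The ring $A$ does not lift up to radical.
\end{theorem}
\begin{proof}
Suppose it does, and take $(R,\mm)$ and $\pi:\cY\to\Spec R$ as in Lemma \ref{l:res}. We will construct $Y$ and $\alpha$ contradicting Proposition \ref{p:hodge}. Put
\[U=\Spec^o\big((R/pR)_{\red}\big),\qquad \cU=\pi^{-1}(U),\qquad \cY_\mm=\pi^{-1}(\mm).\]
The scheme $\cU$ is connected, because $U$ and the fibres of $\pi$ are. Let $u$ be the composite $U\to\Spec^o(A)\to X$. Notice that $u^*L$ is trivial.

\medskip
\noindent\emph{Step 1: extending classes from $U$ to $\cY$.}
If a prime divisor of $\cY$ is disjoint from $\cU$, its image meets $V(p)$ only at $\mm$, and so has dimension at most $1$. Such divisors are therefore exceptional, and finite in number. Call them $D_1,\ldots,D_s$, and put $\cY^\circ=\cY\setminus\bigcup D_j$.

For each open neighbourhood $\Omega$ of $U$ in $\Spec^o(R)$, the complement of $\pi^{-1}(\Omega)$ in $\cY^\circ$ has codimension at least $2$. By Zariski--Nagata purity, removing it does not change $\pi_1(\cY^\circ)$. Taking a base point in $\cU$ and using Theorem \ref{t:lef}, we obtain a homomorphism
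\[\rho:\pi_1(\cY^\circ)\longrightarrow\varprojlim\pi_1(\Omega)=\pi_1(U),\]
whose composite with $\pi_1(\cU)\to\pi_1(\cY^\circ)$ is induced by $\pi$. By Lemma \ref{l:gysin}(i) we get a map
\[\alpha=\rho^*u^*:H^1(X)\longrightarrow H^1(\cY^\circ)=H^1(\cY),\qquad\text{with}\quad \alpha(v)|_{\cU}=(u\pi)^*v .\]

Extend $\alpha h^*$ to a ring homomorphism $H^*(E^2)=\bigwedge^*H^1(E^2)\to H^*(\cY)$, and let $\Theta\in H^2(\cY)$ be the image of $c_1(L_0)$. The class $c_1(L_0)$ is a sum of products of classes of degree $1$, and it vanishes on $U$. By (F1), $\Theta$ vanishes on $\cY^\circ$. Lemma \ref{l:gysin}(ii) and the vanishing of $H^6(E^2)$ give
\begin{equation}\label{e:theta}
\Theta=\sum_j c_j[D_j]\quad (c_j\in\Q_\ell),\qquad\qquad \Theta^3=0 .
\end{equation}

\medskip
\noindent\emph{Step 2: finding the surface $Y$.}
Write $\Div(p)=\sum_F m_FF$ on $\cY$, with $F$ prime divisors and $m_F>0$. Each $D_j\cap F$ lies in the projective $\kk$-scheme $\cY_\mm$, so $D_j\cdot F$ is a class of $2$-cycles on $\cY_\mm$. Put
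\[I(F)=\sum_jc_j\int_{D_j\cdot F}\Theta^2 .\]
Below we use twice that the intersection product of two Cartier divisors is commutative, as a cycle class on the intersection of their supports \cite[Theorem 2.4 and \S20.1]{Fu}.

If $F\subseteq\cY_\mm$, then $F$ is a projective threefold, and $I(F)=\int_F\Theta^3=0$ by \eqref{e:theta}.

If $F\not\subseteq\cY_\mm$, consider the proper map $F\to\Spec A$. Let $\nu:F'\to F$ be the normalized blow-up of the ideal $(z_1,\ldots,z_n)\O_F$, and write $(z_1,\ldots,z_n)\O_{F'}=\O_{F'}(-G)$. The $z_i$ define a morphism $g:F'\to X$ with $g^*L=\O_{F'}(-G)$, which agrees with $u\pi\nu$ on $F'\setminus G$. As $F'$ is normal, $H^1(F')\to H^1(F'\setminus G)$ is injective. So $\nu^*\alpha(v)=g^*v$ for all $v\in H^1(X)$, and hence
\[\nu^*\Theta=c_1(g^*L)=-[G].\]
By the projection formula, commutativity and \eqref{e:theta},
\[I(F)=\sum_jc_j\int_{\nu^*D_j}\Theta^2=-\sum_jc_j\int_{G\cdot\nu^*D_j}\Theta=-\int_G\Theta^2=-(g^*L)^2\cdot G .\]
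Since $L$ is ample, this is an integer $\leq0$, and it is negative if $g(G)=X$. The latter holds when $F$ is the strict transform of a component of $V(p)\subseteq\Spec R$. In that case $F\to\Spec A$ is surjective, so $F'$ maps onto the blow-up of $\Spec A$ at its closed point, whose exceptional divisor is $X$.

Summing over $F$, we conclude that
\[0\neq\sum_Fm_FI(F)=\sum_jc_j\int_{\Div(p)\cdot D_j}\Theta^2 .\]
If $D_j\subseteq V(p)$, then $\Div(p)\cdot D_j=0$, because $\Div(p)$ is principal. So there is a $D=D_j$, not contained in $V(p)$, such that $\Theta^2$ has nonzero integral over $D\otimes_W\kk$.

Since $\pi(D)$ meets $V(p)$ only at $\mm$, it is finite over $W$. Thus $D$ is projective and flat over $W$, of relative dimension $2$. By (F2), $\Theta^2$ has nonzero integral over some component of its geometric generic fibre. Let $Y$ be a resolution of this component. It maps to $\cY[1/p]$, and the composite
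\[H^1(X)\xrightarrow{\ \alpha\ }H^1(\cY)\longrightarrow H^1(Y)\]
satisfies condition (b) of Proposition \ref{p:hodge}.

\medskip
\noindent\emph{Step 3: checking condition} (a).
Fix $i$, put $\Pi=\pi_1^\ell(C)$, and let
\[\rho_i:\pi_1(\cY^\circ[1/p])\longrightarrow\Pi\]
be induced by $\rho$ and $g_iu$. It is enough to show that $\rho_i$ factors through $\pi_1(\cY[1/p])$. Indeed, the map $H^1(C)\to H^1(Y)$ is then induced by a homomorphism $\pi_1(Y)\to\Pi$, and (F1) gives (a). By purity, we must show that $\rho_i(\tau)=1$ whenever $\tau$ lies in an inertia group of some $D_j\not\subseteq V(p)$.

Suppose that $\rho_i(\tau)\neq1$. Choose an open normal subgroup of $\Pi$ not containing $\rho_i(\tau)$, and let $\Pi'$ be generated by this subgroup and $\rho_i(\tau)$. Then $\rho_i(\tau)$ is nontrivial in the abelianization of $\Pi'$. Now $\Pi'=\pi_1^\ell(C')$ for a finite \'etale cover $C'\to C$, so this abelianization is a free $\Z_\ell$-module. Hence there is a continuous homomorphism $\chi:\Pi'\to\Z_\ell$ with $\chi\rho_i(\tau)\neq0$.

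Let $\cZ^\circ\to\cY^\circ[1/p]$ be the connected finite \'etale cover with fundamental group $\rho_i^{-1}(\Pi')$. Let $S$ and $\mathcal N$ be the normalizations of $R[1/p]$ and of $\cY[1/p]$ in its function field. As $\mathcal N$ is excellent of characteristic $0$, it has a projective resolution $\cZ\to\mathcal N$ that is an isomorphism over the regular locus \cite{Te}.

The map $\cZ\to\Spec S$ is projective and birational. The set $\cZ\setminus\cZ^\circ$ lies over finitely many primes of height $3$, so its divisorial components are exceptional. By purity and Lemma \ref{l:gysin}(i), $\chi\rho_i:\pi_1(\cZ^\circ)\to\Z_\ell$ factors through $\pi_1(\cZ)$. On the other hand, $\tau\in\pi_1(\cZ^\circ)$ lies in an inertia group of a prime divisor of $\cZ$ over $D_j$, so it is trivial in $\pi_1(\cZ)$. This contradiction proves (a), and with it the theorem.
\end{proof}

Grothendieck's connectedness theorem allows us to lower the codimension, and so to show that Theorem \ref{t:pos} is optimal.

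Project $X$ isomorphically into $\PP^5$. The pairs formed by a length $2$ subscheme of $X$ and a point of the line it spans make up a variety of dimension $5$. So projection from a general point gives a finite map $X\to X'\subseteq\PP^4$ which is an isomorphism over the complement of a finite subset of $X'$. Let
\[A'=\kk[[z_1,\ldots,z_5]]/\pp\subseteq A\]
be the completed coordinate ring of $X'$.

\begin{theorem}\label{t:sharp}
The domain $A'$ does not lift up to radical. Consequently, all $d$-dimensional domains that are quotients of $\kk[[z_1,\ldots,z_{c+d}]]$ lift up to radical if and only if $c\leq1$ or $d\leq2$.
\end{theorem}
\begin{proof}
Suppose that $A'$ lifts up to radical. Normalizing, we get a $4$-dimensional complete normal local domain $R$ of characteristic $0$ and a finite map $Z=\Spec(R/pR)_{\red}\to\Spec A'$. The finite map $\Spec A\to\Spec A'$ is an isomorphism outside a closed set of dimension at most $1$. Let $\Sigma\subseteq Z$ be the preimage of this set, and $Z^\circ=Z\setminus\Sigma$. Let $Z'$ be the reduced closure of $Z^\circ$ in $Z\times_{\Spec A'}\Spec A$. Then $Z'\to Z$ is finite and surjective, and it is an isomorphism over $Z^\circ$.

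Let $z\in\Sigma$ and $e=\dim R_z$, so that $e\geq3$. The strict henselization $R_z^{sh}$ is excellent and normal, so its completion is a domain. The preimage of $\Sigma$ in its spectrum has dimension at most $e-3$. By Theorem \ref{t:conn} and faithful flatness, $Z^\circ\times_ZZ_z^{sh}$ is connected. It is dense in $Z'\times_ZZ_z^{sh}$, which is therefore connected. Being finite over a henselian local scheme, $Z'\times_ZZ_z^{sh}$ is then local.

So every geometric fibre of $Z'\to Z$ is a single point, and $Z'\to Z$ is a finite universal homeomorphism of reduced schemes. Hence $\O(Z')^q\subseteq\O(Z)$ for some power $q$ of $p$. Since Frobenius is finite on $A$, the map $a\mapsto a^q$ gives a finite homomorphism $A\to(R/pR)_{\red}$. By Lemma \ref{l:equiv}, this contradicts Theorem \ref{t:main}.

For $c\geq2$ and $d\geq3$, the ring $A'[[t_1,\ldots,t_{d-3}]]$ is a quotient of $\kk[[z_1,\ldots,z_{c+d}]]$. If it were $(R/pR)_{\red}$ with $R$ complete of dimension $d+1$, then the quotient of $R$ by liftings of the $t_i$ would satisfy Lemma \ref{l:equiv}(iii) for $A'$. The remaining cases are Theorem \ref{t:pos}.
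\end{proof}

\begin{corollary}
Let $O$ be a discrete valuation ring of characteristic $0$ with residue field $\kk$. No closed subscheme of $\PP^4_O$, flat over $O$, has special fibre with support $X'$. That is, no positive multiple of the cycle $[X']$ lifts to an effective cycle in characteristic $0$.
\end{corollary}
\begin{proof}
The completed homogeneous coordinate ring of such a subscheme would satisfy Lemma \ref{l:equiv}(iii) for $A'$.
\end{proof}

We now return to the problem of Grothendieck and Hochster. Let $f\in W[z_1,\ldots,z_5]$ be a form lifting a nonzero form of $\pp$, and put
\[S=W[[z_1,\ldots,z_5,t]]/(p-tf).\]
This is a ramified regular local ring of dimension $6$. The kernel $\mathfrak P$ of the surjection $S\to A'[[t]]$ is a prime of height $2$.

\begin{corollary}\label{c:hoc}
Let $Q\to S$ be any surjection from a complete unramified regular local ring. There is no finitely generated $Q$-module $N$ such that
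\[\dim N=\dim Q-2\qquad\text{and}\qquad\Supp(N\otimes_QS)=V(\mathfrak P).\]
In particular, no finitely generated $S$-module with support $V(\mathfrak P)$ lifts to $Q$, and none has a Serre lift (a lift preserving the codimension) in the sense of \cite{KS}.
\end{corollary}
\begin{proof}
Liftings to $Q$ of $z_1,\ldots,z_5,t$ form, together with $p$, part of a regular system of parameters. Complete it by elements $w_1,\ldots,w_r$ of the kernel of $Q\to S$. Then $Q=W[[z,t,w]]$, and the kernel is $(p-tf,w)$. If $N$ existed, it would have dimension $5+r$, so the ring
\[R=Q/\big(\operatorname{Ann}N+(t,w)\big)\]
would have dimension at least $4$. Since $(p,t,w)=(p-tf,t,w)$, we would have $(R/pR)_{\red}=A'$, and so $\dim R=4$. This contradicts Lemma \ref{l:equiv} and Theorem \ref{t:sharp}.
\end{proof}

Two natural cases of Question \ref{q:main} are not settled here. The ring $A$ has depth $2$, because $H^1(X,\O_X)\neq0$, and our obstruction relies on the fundamental group of its punctured spectrum.

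\begin{problem}
Does every complete Cohen--Macaulay local domain with coefficient field $\kk$ lift up to radical?
\end{problem}

\begin{problem}
Is there a normal isolated singularity over $\kk$, with simply connected punctured spectrum, that does not lift up to radical?
\end{problem}

\end{document}
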